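\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corr}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\newtheorem{introcorr}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{opr}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ntn}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Word}{\operatorname{Word}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\pr}{\mathrm{pr}}
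\newcommand{\id}{\mathrm{id}}

\title{The homotopy theories presented by Quillen's model categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a small $\infty$-category is the localisation of a closed model
category, in Quillen's original sense, if and only if it has finite limits and
finite colimits. The model category can be taken proper. In particular, every
small stable $\infty$-category comes from a pointed model category. We find the
model inside a freely generated $\infty$-category, whose mapping spaces we
compute with a bifibration of sections.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Model categories and their localisations}
In this paper a \emph{model category} is a closed model category as Quillen
defined it \cite{Q1,Q2}. It has finite limits and colimits, and its
factorisations need not be functorial. Inverting the weak equivalences of a
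model category $\cM$ gives an $\infty$-category $L\cM$, which has finite limits
and colimits \cite{BHH,CIS}. We determine which $\infty$-categories arise in
this way.

Two neighbouring questions have known answers. Combinatorial model categories
present exactly the presentable $\infty$-categories, by work of Simpson, Dugger
and Lurie; see \cite{DUG}, \cite[A.3.7.6]{HTT} and the refinement \cite{PAV}.
Cofibration categories present exactly the finitely cocomplete
$\infty$-categories, by a theorem of Szumi{\l}o \cite{SZ,KS}. Szumi{\l}o points
out that each framework of homotopical algebra poses a problem of this kind, and
that his solution does not appear to extend to model categories. The question
for model categories is also recorded, in its variant with all small limits and
colimits, in the survey \cite{AC}. Outside the presentable case there are
constructions for particular classes, such as pro-categories \cite{BHH}.

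Let $\cC$ be a small $\infty$-category with finite limits and colimits. It
embeds into $\Ind(\cC)$, so it is a full subcategory of some $L\cM$. The objects
of $\cM$ with homotopy type in $\cC$ usually fail to form a model category,
because a model category has \emph{all} finite strict limits and colimits. It
must contain the quotient of $X\times X$ by the symmetry, and the equaliser of
any two maps between fibrant objects. Nothing keeps the homotopy types of such
objects inside $\cC$. Since $\cC$ has no infinite colimits, the small object
argument is not available either.

\subsection*{Free categories and sections}
We make the strict limits and colimits manageable by making everything else
generic. We build an $\infty$-category $\cN$ with finite colimits by freely
adjoining factorisations $X\to Z\to Y$, pullbacks $W\times_Y Z$, and solutions
of lifting problems. Its universal property gives a functor $\cN\to\cC$. The
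model category will be a full subcategory of $\cN$ whose mapping spaces are
sets.

The main task is to compute mapping spaces in $\cN$. The functors
$\Map(W\times_YZ,-)$ do not preserve colimits, so the universal property does
not apply to them. Our remedy resembles a step in Balzin's work on Segal sections
\cite[1.3, 3.2]{BAL}. Faced with transition functors that lack adjoints, Balzin
passes to sections over strings of arrows. These form a bifibration, where
limits and colimits are accessible, and the original objects reappear as
sections of a special kind. We treat the transformation
$\Map(W,-)\to\Map(W\times_YZ,-)$ in a similar way. Its extensions to strings
\[
\Map(W,A)\longrightarrow H\longrightarrow \Map(W\times_YZ,A)
\]
form a bifibration over $\cN$, to which the universal property does apply. The
resulting section gives a normal form for maps (Theorem \ref{normal}).

Obtaining a section from freeness is the gluing argument of categorical logic,
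due to Freyd; see \cite{LS}. The normal form is an analogue of Whitman's
condition for free lattices \cite{WH} and of Joyal's softness for free
bicompletions \cite{JOY}. We use it to compute equalisers by a version of
Robinson's unification \cite{ROB}, and images by finite fibrewise joins (compare
\cite{RIJ}).

\subsection*{Summary of results}
The following is Theorem \ref{main} below.

\begin{introthm}\label{intromain}
A small $\infty$-category $\cC$ is equivalent to $L\cM$ for some model category
$\cM$ if and only if it has finite limits and finite colimits. In that case
$\cM$ can be chosen small and proper, and pointed if $\cC$ is pointed.
\end{introthm}

No compatibility between the limits and the colimits of $\cC$ is assumed.

\begin{introcorr}
Every small stable $\infty$-category is the localisation of a pointed proper
model category. Every small model category has the same localisation as a proper
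one.
\end{introcorr}

This covers finite spectra and the perfect modules over any ring spectrum. The
categories we construct have finite limits and colimits only, and we make no
claim about functorial factorisations.

\subsection*{Organisation of the paper}
Section \ref{secfree} constructs $\cN$ and proves the normal form. Section
\ref{sectame} singles out the ordinary category $\cM\subset\cN$ of tame objects.
Section \ref{seclim} shows that $\cM$ has finite limits and colimits. These
three sections do not involve $\cC$, which enters with the model structure in
Section \ref{secmodel}.

\section{Free categories with projections}\label{secfree}

We use the language of \cite{HTT} and write $\cS$ for the $\infty$-category of
spaces. Initial and terminal objects are denoted $0$ and $1$. We put
$A(T)=\Map(T,A)$ and call the elements of $A(1)$ \emph{points}.

\subsection{Signatures}

\begin{opr}
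A \emph{category with projections} is an $\infty$-category with finite colimits,
a terminal object, and a class of maps called \emph{projections}. Equivalences
are projections, and all base changes of a projection exist and are projections.
A functor is \emph{exact} if it preserves finite colimits, the terminal object,
projections, and pullbacks along projections.
\end{opr}

An $\infty$-category with finite limits and colimits is an example, with all
maps as projections.

Let $\cK$ be the $\infty$-category of small categories with projections and
exact functors. Among $\infty$-categories with marked arrows and marked cones of
the four relevant shapes, it is cut out by orthogonality to maps between compact
objects: these say that the marked cones exist uniquely and are universal. So
$\cK$ is compactly generated, and its filtered colimits are computed on the
underlying $\infty$-categories. In particular we can adjoin data freely, by
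pushouts in $\cK$. The resulting universal properties also hold for large
targets, which are filtered unions of small ones.

\begin{opr}
A \emph{signature} is a continuous chain $(\cN_\alpha)_{\alpha\le\gamma}$ in
$\cK$ that starts with the initial object, and in which $\cN_{\alpha+1}$ is
obtained from $\cN_\alpha$ by freely adjoining one of the following.
\begin{enumerate}
\item A \emph{sort} $Z$, of \emph{index} $\alpha(Z)=\alpha$. This is a
factorisation
\[
X_Z\xrightarrow{\ i_Z\ }Z\xrightarrow{\ p_Z\ }Y_Z
\]
of a given map of $\cN_\alpha$, in which $p_Z$ is a projection.
\item A \emph{letter} $\ell:Z\to Z'$ between earlier sorts. This is a diagonal
filler for a given square from $i_Z$ to $p_{Z'}$ in $\cN_\alpha$.
\end{enumerate}
\end{opr}

Until Section \ref{secmodel} we fix a signature and put $\cN=\cN_\gamma$. We
often drop the subscript $Z$.

\begin{ntn}
Write $\Word(Z,Z')$ for the set of finite, possibly empty, composable strings of
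letters from $Z$ to $Z'$. Words form a free category, and each word defines a
map in $\cN$.

A \emph{test} is a sort $Z$ with a map $W\to Y_Z$ in $\cN$. We write
$W.Z=W\times_{Y_Z}Z$, with maps $\pr:W.Z\to W$ and $z:W.Z\to Z$. A map
$q:W'\to W$ induces $q.Z:W'.Z\to W.Z$. A \emph{plot} of $A$ is a test together
with a map $W.Z\to A$. It is \emph{degenerate} if it factors through $\pr$. A
plot of a sort \emph{is a word} if it has the form $wz$ for a word $w$.
\end{ntn}

\begin{lemma}\label{present}
Every object of $\cN_\alpha$ is obtained from $0$ and $1$ by finitely many
pushouts and operations $W\mapsto W.Z$ with $\alpha(Z)<\alpha$.
\end{lemma}
\begin{proof}
These objects span a category with projections, the projections being the
equivalences and the maps $W.Z\to W$. By induction it contains each sort
$Z=Y.Z$, and the identity of $\cN_\alpha$ factors through it.
\end{proof}

We call such an expression a \emph{presentation}. Its \emph{dimension} is the
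ordinal defined as follows. It is zero for $0$ and $1$. For a pushout it is the
largest dimension of the three terms. For $W.Z$ it is
$d\oplus\omega^{\alpha(Z)}$, where $d$ is the dimension of the presentation of
$W$ and $\oplus$ is the natural sum.

\subsection{The bifibration of sections}

For a pushout $A\sqcup_{X_Z}Z$ we denote the canonical map from $Z$ by $\chi$.

\begin{thm}\label{normal}
Let $T=W.Z_0$ be given by a test.
\begin{enumerate}
\item The functor $\Map(1,-)$ preserves finite colimits and inverts every $i_Z$.
\item If $A=\colim A_i$ is a finite colimit in $\cN$, then
\[
A(T)\simeq A(W)\sqcup_{\colim A_i(W)}\colim A_i(T).
\]
\item If $B=A\sqcup_{X_Z}Z$, then
\[
B(T)\simeq\bigl(B(W)\sqcup_{A(W)}A(T)\bigr)\sqcup\Word(Z_0,Z),
\]
where a word $w$ corresponds to $\chi wz$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $D=\Map(W,-)$ and $E=\Map(T,-)$. Restriction to the long edge,
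$\Fun([2],\cS)\to\Fun([1],\cS)$, is a cartesian and cocartesian fibration. Let
$\cG\to\cN$ be its pullback along $D\to E$. An object of $\cG$ is an object $A$
with a factorisation $DA\to H\to EA$. Limits and colimits in $\cG$ are computed
by transport to a single fibre \cite[4.3.1]{HTT}. Thus the colimit of a finite
diagram $(A_i,H_i)$ lies over $A=\colim A_i$ and has middle term
\begin{equation}\label{correction}
DA\sqcup_{\colim DA_i}\colim H_i .
\end{equation}
If $\lim A_i$ exists, the limit has middle term $\lim H_i$, since $E$ preserves
limits. Declare a map of $\cG$ to be a projection if its image in $\cN$ is one.
Then $\cG\to\cN$ is an exact functor.

We construct an exact section $A\mapsto(DA\to HA\to EA)$ by induction along the
signature. For a sort $Z$ put
\begin{equation}\label{sortsection}
HZ=(DZ\sqcup_{DX}HX)\ \sqcup\ \bigl(\Word(Z_0,Z)\times_{EY}HY\bigr),
\end{equation}
where $w$ is sent to $wz\in EZ$. The maps $HX\to HZ\to HY$ are the evident ones.
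For a letter $\ell:Z\to Z'$ we need a filler in $\cG$ lying over $\ell$. The
first summand of (\ref{sortsection}) is the cocartesian transport of $HX$ along
$i_Z$, so on it the filler exists and is unique. On the second summand we must
lift a given map with values in $EZ'\times_{EY'}HY'$ to $HZ'$. Its first
component sends $(w,h)$ to $\ell wz$. So concatenation with $\ell$ lifts it to
$\Word(Z_0,Z')\times_{EY'}HY'\subset HZ'$.

We claim that $\theta:H\to E$ is an equivalence. The identity of $W$ and the
empty word define an element $\eta$ of $HT=HW\times_{HY_{Z_0}}HZ_0$ with
$\theta\eta=\id_T$. By the Yoneda lemma it gives $\sigma:E\to H$ under $D$ with
$\theta\sigma\simeq\id$. So $\theta_A$ is an equivalence exactly when
$e_A=\sigma_A\theta_A$ is one. The objects with this property include $1$. They
are closed under pullbacks along projections, which $H$ preserves, and under
finite colimits, by (\ref{correction}).

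Suppose that $X_Z$ and $Y_Z$ have the property. Then $e_Z$ restricts to an
equivalence of the first summand of (\ref{sortsection}). The second summand has
one contractible component for each word $w$. The map $e_Z$ sends this component
to $H(wz)\eta$, which lies in the same component by construction. So $Z$ has the
property, and Lemma \ref{present} proves the claim.

Now (\ref{correction}) gives (2), and (\ref{sortsection}) gives (3) for $A=X$.
The general case of (3) follows from these two. For (1), repeat the argument
with $D=\emptyset$ and $E=\Map(1,-)$, omitting the second summand of
(\ref{sortsection}) and taking for $\eta$ the point of $H1$.
\end{proof}

\subsection{Recognising colimits}

We regard $\Ind(\cN)$ as the $\infty$-category of presheaves on $\cN$ that send
finite colimits to limits. Limits are taken there until we know that they lie in
$\cN$. The notions of point and plot make sense for its objects.

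By Lemma \ref{present}, a map in $\Ind(\cN)$ is an equivalence provided that it
is one at $1$, and that it is one at $W.Z$ whenever it is one at $W$. The same
holds for monomorphisms. We call this \emph{induction on the source}.

\begin{lemma}\label{glue}
Let $(V_i)$ be a finite diagram in $\cN$ with a cocone to $V\in\Ind(\cN)$, and
put $\tilde V(T)=\colim V_i(T)$. Suppose that $\tilde V(1)\simeq V(1)$, and that
\[
V(W.Z)\simeq V(W)\sqcup_{\tilde V(W)}\tilde V(W.Z)
\]
for every test. Then $V\simeq\colim V_i$. In particular $V\in\cN$.
\end{lemma}
\begin{proof}
Use Theorem \ref{normal}(1,2) and induction on the source.
\end{proof}

Consider finitely many cocones with vertex $V$, indexed by finite posets $I_a$.
A single map to $V$ counts as a cocone. Their \emph{join} is the diagram of
fibre products over $V$, indexed by $\prod I_a^{\triangleright}$ with its top
element removed. The fibre of its objectwise colimit over $x\in V(T)$ is the
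topological join of the corresponding fibres for the given cocones. So it is
contractible as soon as one of these is.

\begin{prop}\label{products}
If $S$ and $S'$ have presentations of dimensions $d$ and $d'$, then $S\times S'$
lies in $\cN$. It has a presentation of dimension at most $d\oplus d'$ that uses
no new sorts.
\end{prop}
\begin{proof}
Induct on the total length of the presentations. We have $1\times S'=S'$ and
$(W.Z)\times S'=(W\times S').Z$. So assume that $S=\colim S_i$ and
$S'=\colim S'_j$ are both empty colimits or pushouts. The join of the cocones
$(S_i\times S')$ and $(S\times S'_j)$ has terms covered by the induction. The
map from its objectwise colimit to $S\times S'$ is the pushout product of
$\tilde S\to S$ and $\tilde S'\to S'$. By Theorem \ref{normal}, each of these
two maps is an equivalence at $1$, and its value at $W.Z$ is a cobase change of
its value at $W$. Both properties pass to the pushout product, so Lemma
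\ref{glue} applies.
\end{proof}

\section{Tame objects}\label{sectame}

\subsection{Formal objects}

\begin{opr}
A \emph{formal object} is an object of $\cN$ with an expression that builds it
from $1$ by binary products and pushouts $U\mapsto U\sqcup_{X_Z}Z$. A
\emph{context} over $C\in\cN$ is an iterated pullback $S=C.Z_1\cdots Z_n$. Its
\emph{variables} are the maps $z_k:S\to Z_k$.
\end{opr}

\begin{lemma}\label{formal}
Let $U$ be formal. Then every $U(T)$ is a set, and every $U(W)\to U(W.Z)$ is
injective. For $B=U\sqcup_{X_Z}Z$ the map $U\to B$ is a monomorphism, and for
every context
\begin{equation}\label{three}
B(S)=B(C)\ \sqcup\ \bigl(U(S)\setminus U(C)\bigr)\ \sqcup\
\coprod_{k=1}^n\Word(Z_k,Z).
\end{equation}
\end{lemma}
\begin{proof}
The first two properties hold for $1$ and pass to products. If they hold for
$U$, then Theorem \ref{normal}(3) gives (\ref{three}) for $n=1$, and hence for
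all $n$. Since $B(1)=U(1)$, induction on the source shows that $B$ takes values
in sets and that $U\to B$ is a monomorphism.
\end{proof}

Let $h:S\to U$ be a map from a context to a formal object. We decompose it along
the expression of $U$. If $h$ factors through $C$, we stop. If $U$ is a product,
we treat the two components. Otherwise $U=U'\sqcup_XZ$, and by (\ref{three})
either $h$ lands in $U'$, where we continue, or $h=\chi wz_k$. The outcome is
the \emph{standard form}
\begin{equation}\label{standard}
h=m\,(h_0,\ \chi w_1z_{k_1},\ \dots,\ \chi w_rz_{k_r}).
\end{equation}
Here $h_0$ is a map from $C$ to a formal object, and $m$ is built by products
and composition from identities and inclusions $U'\to U'\sqcup_XZ$. We say that
$h$ \emph{uses} the variables $z_{k_1},\dots,z_{k_r}$.

\begin{rem}\label{persist}
A plot of a formal object is nondegenerate exactly when it uses $z$. Suppose
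that $h$ uses $z_k$, and that $x$ is a plot of $S$ for which $z_kx$ is a word.
Then $hx$ is nondegenerate, by (\ref{three}). In particular, if $h$ is a
nondegenerate plot of a formal object, then so is $h\circ(q.Z)$ for every $q$.
\end{rem}

\subsection{Covers and closed embeddings}

\begin{opr}
The \emph{covers} form the smallest class of maps of $\cN$ that contains the
equivalences, the maps $W.Z\to W$ and the maps
$S_1\sqcup S_2\to S_1\sqcup_{S_0}S_2$, and that is closed under composition,
finite sums and $q\mapsto q.Z$.
\end{opr}

\begin{lemma}\label{covers}
Let $q:S'\to S$ be a cover and $U$ a formal object.
\begin{enumerate}
\item Every map $T\to S$ lifts to $S'$ after a cover of $T$.
\item The map $U(S)\to U(S')$ is injective.
\item A map $h:S'\to U$ factors through $q$ provided that $ha=hb$ for all pairs
of maps $a,b$ with $qa\simeq qb$.
\end{enumerate}
\end{lemma}
\begin{proof}
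We prove the statements in turn, each by induction on $q$.

(1) Projections, composites and maps $q.Z$ are immediate. In the remaining cases
$S=\colim S_i$, and the claim holds for maps that factor through some $S_i$.
Induct on a presentation of $T$. A point factors through some $S_i$. For a
pushout, take the sum of the covers of its terms. A plot $W.Z\to S$ factors
through some $S_i$ or through $W$, by Theorem \ref{normal}(2). In the second
case use $r.Z$ for a suitable cover $r$ of $W$.

(2) Only $q.Z$ needs an argument. Induct on $U$, and let two plots of
$U'\sqcup_XZ'$ agree after $q.Z$. By Remark \ref{persist} they lie in the same
summand of (\ref{three}). In the first summand use the statement for $q$, and in
the second the statement for $U'$. In the third, restriction does not change the
word.

(3) Call such an $h$ invariant. Sums and pushouts are immediate. For $W.Z\to W$,
the two restrictions of $h$ to $W.Z.Z$ agree. One of them is degenerate, so $h$
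is degenerate by Remark \ref{persist}. For a composite $q_1q_2$ we have
$h=h_1q_2$, and $h_1$ is invariant for $q_1$ by (1) and (2). For $q.Z$, write
$h$ in standard form. If $qa\simeq qb$, then $h\circ(a.Z)=h\circ(b.Z)$, and so
$h_0a=h_0b$. Thus $h_0$ factors through $q$, and $h$ factors through $q.Z$.
\end{proof}

\begin{opr}
A monomorphism $A\to B$ in $\Ind(\cN)$ is a \emph{closed embedding} if a map
$x:S\to B$ lies in $A$ whenever $xq$ does for some cover $q$. An \emph{equaliser
in $S$} is the equaliser of two maps from $S$ to a formal object.
\end{opr}

Closed embeddings are stable under composition, products and base change.
Equalisers are closed by Lemma \ref{covers}(2). They are stable under base
change and finite intersections.

\begin{lemma}\label{criterion}
A monomorphism $A\to U$ with $U$ formal is closed if the following hold.
\begin{enumerate}
\item[(a)] A map $x:W\to U$ lies in $A$ whenever $x\circ\pr$ does.
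\item[(b)] A nondegenerate plot $x$ lies in $A$ whenever $x\circ(q.Z)$ does for
some cover $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Induct on the cover. Sums and pushouts are automatic for $A\in\Ind(\cN)$. The
only other case not assumed is that of $q.Z$ and a degenerate plot, and (a)
reduces it to $q$.
\end{proof}

\begin{lemma}\label{closed}
Let $U$ be formal, let $A\to U$ be a closed embedding with $A\in\cN$, and let
$X_Z\to A$ be any map. Then
\[
0\to1,\qquad U\to U\sqcup_XZ,\qquad A\sqcup_XZ\to U\sqcup_XZ
\]
are closed embeddings. If $X_Z$ has a closed embedding into a formal object,
then so does $Z$, and $X_Z$ is an equaliser in $Z$.
\end{lemma}
\begin{proof}
By Theorem \ref{normal}, the object $0$ has no points and $0(W.Z)\simeq0(W)$.
The value of $A\sqcup_XZ$ at $W.Z_0$ is the disjoint union of its value at $W$,
the nondegenerate plots of $A$, and the words. Induction on the source shows
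that the three maps are monomorphisms satisfying (a). Condition (b) follows from
Remark \ref{persist} and the closedness of $A$.

For the last sentence take $A=X$. The equaliser of the two maps
$Z\to U\sqcup_XZ\sqcup_XZ$ contains $X$. It has the same points and the same
nondegenerate plots as $X$, so the two agree.
\end{proof}

In particular the map $m$ in (\ref{standard}) is a closed embedding.

\subsection{Tame sorts}

\begin{opr}\label{tame}
We define \emph{tame} sorts by induction on the index. A sort $Z$ is tame if:
\begin{enumerate}
\item $X_Z$ and $Y_Z$ have presentations that use only earlier tame sorts;
\item they have closed embeddings $X_Z\to\hat X_Z$ and $Y_Z\to\hat Y_Z$ into
formal objects;
\item the map $Y_Z\to\hat Y_Z$, and the product cones and pushouts in the
expression of $\hat Y_Z$, come from a map, spans and pushouts in
$\cN_{\alpha(Z)}$.
\end{enumerate}
We fix such data for each tame sort. Let $\cT\subset\cN$ be the full subcategory
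of objects having a presentation that uses only tame sorts, and let $\dim S$ be
the least dimension of such a presentation. An object of $\cT$ is \emph{tame} if
it has a closed embedding into a formal object. The tame objects span a full
subcategory $\cM\subset\cT$.
\end{opr}

By Lemma \ref{formal}, $\cM$ is an ordinary category. The subcategory $\cT$ is
closed under finite colimits and, by Proposition \ref{products}, under products.
For a tame sort we have $\dim X_Z<\omega^{\alpha(Z)}$.

Let $S=C.Z_1\cdots Z_n$ be a context of tame sorts. Write $k\prec l$ if
$pz_l:S\to\hat Y_{Z_l}$ uses $z_k$. This implies $k<l$. If $k\not\prec k+1$,
then $pz_{k+1}$ factors through $C.Z_1\cdots Z_{k-1}$, and the two variables can
be exchanged without affecting standard forms. So the variables can be listed in
any order compatible with $\prec$.

\begin{opr}
A plot $x$ of $S$ is \emph{regular} if its component in $C$ is degenerate, each
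$z_kx$ is either degenerate or a word $x_kz$, and the set $G(x)$ of indices of
the second kind is nonempty.
\end{opr}

\begin{lemma}\label{regular}
Let $x$ be a regular plot of $S$.
\begin{enumerate}
\item For $h:S\to U$ with $U$ formal, $hx$ is nondegenerate exactly when $h$
uses some $z_k$ with $k\in G(x)$. In particular $G(x)$ is closed upwards under
$\prec$.
\item If $k,l\in G(x)$ and $x_k=wx_l$ for a word $w$, then there is no chain
$k\prec\dots\prec l$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from (\ref{standard}) and Remark \ref{persist}.

For (2) we define an exact functor $\rho$ from $\cN$ to pointed sets, by
induction along the signature. On a sort it will have the form
\[
\rho Z=\rho X\sqcup Z^\circ,\qquad
Z^\circ=\{(y,t)\in\rho Y\times\mathbb N:\ t>|y|\}.
\]
We call $t$ the height of $(y,t)$. If $Z$ is not tame, put $|y|=0$. If it is
tame, define $|y|$ through $Y\to\hat Y$ by recursion on the expression of
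$\hat Y$. The function $|\cdot|$ is zero on $\rho1$. On a product it is the
maximum of its values on the two components. On
$\rho(U\sqcup_{X'}Z')=\rho U\sqcup Z'^\circ$ it is extended from $\rho U$ by the
height. By Definition \ref{tame}(3), this uses only values of $\rho$ that are
already defined. A letter filling a square with sides $u:X\to Z'$ and
$v:Z\to Y'$ acts by $u$ on $\rho X$, and on $Z^\circ$ by
\[
(y,t)\longmapsto\bigl(v(y,t),\ \max(t,|v(y,t)|+1)\bigr).
\]
Thus words preserve the sets $Z^\circ$ and do not lower heights.

Let $W.Z$ be the source of $x$. Since $\rho W$ is nonempty, some element of
$\rho(W.Z)$ lies over $Z^\circ$. Let $s\in\rho S$ be its image. For $k\in G(x)$
the element $z_k(s)$ lies in $Z_k^\circ$; let $t_k$ be its height. If $k\in G(x)$
and $k\prec l$, then $t_l>|pz_l(s)|\ge t_k$. On the other hand, $x_k=wx_l$ gives
$t_k\ge t_l$.
\end{proof}

\section{Limits and colimits of tame objects}\label{seclim}

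\subsection{Equalisers}

\begin{thm}\label{equalisers}
Let $S\in\cT$.
\begin{enumerate}
\item Every equaliser $V$ in $S$ lies in $\cT$, and $\dim V\le\dim S$.
\item Every descending sequence of equalisers in $S$ is eventually constant.
\end{enumerate}
\end{thm}
\begin{proof}
We induct on the dimension of a presentation of $S$ by tame sorts, and then on
its length. Write $S=C.Z_1\cdots Z_n$, where $C$ is presented as $0$, as $1$ or
as a pushout, and put $S_k=C.Z_1\cdots Z_k$. If $C=1$ and $n=0$, then either
$V=1$, or $V$ has no points and $V=0$ by Lemma \ref{glue}. We exclude this case
from now on.

\emph{Step 1: simplifying the equations.}
Split each equation in a product into its components. Regard an equation in
$U\sqcup_XZ$ as an equation in $U$ if both sides land there. Discard equations
whose sides are equal. We are left with finitely many equations $f=g$ in objects
$U\sqcup_XZ$, where $f$ and $g$ are different and do not both land in $U$.

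Let $x$ be a regular plot lying in $V$, and suppose that one of these equations
uses a variable from $G(x)$. Then $fx=gx$ is nondegenerate, so neither side
factors through $C$. By (\ref{three}) one side is $\chi w_1z_k$, with
$k\in G(x)$. Its composite with $x$ does not land in $U$, so the other side is
$\chi w_2z_l$, with $l\in G(x)$. Hence $w_1x_k=w_2x_l$ as words. Since $f\ne g$,
we have $k\ne l$. One of $w_1,w_2$ is a left factor of the other, say
$w_2=w_1w$. Then $x_k=wx_l$, so $x$ lies in the equaliser
\begin{equation}\label{relation}
\{z_k=wz_l\}\subset S .
\end{equation}
This equaliser depends only on the equation.

\emph{Step 2: unconstrained variables.}
Suppose that there is a regular plot $x$ in $V$ such that no equation uses a
variable from $G(x)$. By Lemma \ref{regular}(1) we can list these variables
last. Then $V=V'.Z_{r+1}\cdots Z_n$ for an equaliser $V'$ in $S_r$, with $r<n$,
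and (1) follows by induction. In the next two steps we assume that there is no
such plot.

\emph{Step 3: smaller pieces.}
Call a \emph{piece} any of the finitely many equalisers (\ref{relation}) that
arise in Step 1, and any of the subobjects $\{z_k\in X_{Z_k}\}$. The latter are
equalisers by Lemma \ref{closed}. Every regular plot in $V$ lies in a piece. We
claim that each piece lies in $\cT$ and has smaller dimension than the
presentation of $S$.

For (\ref{relation}), Lemma \ref{regular}(2) lets us reorder the variables so
that $l<k$. The piece is then $V'.Z_{k+1}\cdots Z_n$, where $V'$ is the
equaliser in $S_{k-1}$ of $pwz_l$ and the structure map to $Y_{Z_k}$. The piece
$\{z_k\in X_{Z_k}\}$ has the same form, with $V'=S_{k-1}\times_{Y_{Z_k}}X_{Z_k}$
an equaliser in $S_{k-1}\times X_{Z_k}$. In both cases the claim follows from
the induction, Proposition \ref{products} and the bound on $\dim X_{Z_k}$.

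\emph{Step 4: gluing.}
Let $(C_i)$ be the span presenting $C$ if $C$ is a pushout, and the empty
diagram otherwise. Let $\tilde C$ be its objectwise colimit. For every test
$T=W.Z$ we have
\begin{equation}\label{base}
C(T)\simeq C(W)\sqcup_{\tilde C(W)}\tilde C(T).
\end{equation}
Form the join of the cocone $(V\times_CC_i)$ and the maps $V\cap R\to V$, where
$R$ runs over the pieces. Each term is an equaliser in a piece or in some
$C_i.Z_1\cdots Z_n$, so the induction applies to it. To prove (1), it remains to
check the hypotheses of Lemma \ref{glue} for this diagram.

At the source $1$, either $\tilde C(1)\simeq C(1)$, or $C=1$ and $n\ge1$. In the
second case every point lies in $\{z_1\in X_{Z_1}\}$. In both cases
$\tilde V(1)\simeq V(1)$.

Let $V^*(T)\subset V(T)$ consist of the components that lie in no piece, and
define $V^*(W)$ likewise. Pieces are closed, so $V^*(W)$ is the preimage of
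$V^*(T)$. The map $\tilde V\to V$ is an equivalence outside $V^*$, and over
$V^*$ it is a base change of $\tilde C\to C$. Suppose that $x\in V^*(T)$ has
degenerate component in $C$. No $z_kx$ lies in $X_{Z_k}$, and $x$ is not
regular, so all the $z_kx$ are degenerate. Since $V\to C\times\prod Z_k$ is a
closed embedding, it follows that
\[
V^*(W)\simeq C(W)\times_{C(T)}V^*(T).
\]
Over $V^*(T)$, the required pushout is therefore the base change of (\ref{base})
along $V^*(T)\to C(T)$. This proves (1).

\emph{Step 5: descending sequences.}
Let $V_1\supset V_2\supset\cdots$ be equalisers in $S$. Suppose that all of them
fall under Step 2. Then infinitely many are pulled back from the same shorter
context. The corresponding equalisers there are descending, by closedness, and
the induction applies. Otherwise some $V_t$ falls under Step 3. Its pieces
contain the regular plots of all later terms. So Step 4 expresses the later
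terms as colimits of finite diagrams of the same shape. At each vertex we get a
descending sequence of equalisers in a fixed smaller object, and it stabilises
by induction.
\end{proof}

\begin{corr}\label{limits}
The category $\cM$ is closed under finite limits in $\cN$. It contains $0$ and
the tame sorts, and it is closed under pushouts along $i_Z$ for tame $Z$.
\end{corr}
\begin{proof}
Combine Proposition \ref{products}, Theorem \ref{equalisers}(1) and Lemma
\ref{closed}.
\end{proof}

\subsection{Images}

A \emph{cell} of $S$ is a map $W.Z\to S$ with $W\in\cT$ and $Z$ tame. A plot of
$S$ is \emph{generic} in this cell if it has a lift to $W.Z$ whose component in
$Z$ is a word.

\begin{lemma}\label{cells}
An object $S\in\cT$ has finitely many points up to homotopy. It has finitely
many cells $W_j.Z_j\to S$, with $\dim W_j\oplus\omega^{\alpha(Z_j)}\le\dim S$,
such that every nondegenerate plot of $S$ is generic in one of them.
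\end{lemma}
\begin{proof}
Induct on the dimension and then on the length of a presentation. Theorem
\ref{normal} settles the claim about points, and the cases of $0$, $1$ and
pushouts. Let $x$ be a nondegenerate plot of $S=W.Z$.

If $zx$ is a word, take $S$ itself as a cell. If $zx$ lies in $X$, use the cells
of $W\times_YX$, which has smaller dimension by Theorem \ref{equalisers}.
Otherwise $zx$ is degenerate. Then the component of $x$ in $W$ is nondegenerate,
so it is generic in a cell $W_j.Z_j$ of $W$. Since $pzx$ is degenerate, Remark
\ref{persist} shows that $W_j.Z_j\to Y$ factors through $W_j$. So $x$ is generic
in the cell $(W_j.Z).Z_j\to S$.
\end{proof}

\begin{opr}
Let $f:S\to U$ be a map. A plot $x:W.Z\to U$ \emph{lifts locally} if there are a
cover $W'\to W$ and a context $W'.Z.Z'_1\cdots Z'_r$ on which the restriction of
$x$ lifts to $S$.
\end{opr}

\begin{thm}\label{images}
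Let $S\in\cT$ and let $U$ be formal. Every $f:S\to U$ factors through a closed
embedding $I\to U$, with $I\in\cT$, such that every map to $I$ lifts to $S$
after a cover and every plot of $I$ lifts locally.
\end{thm}

We call $I$ the \emph{image} of $f$.

\begin{proof}
Induct on $\dim S$. Choose cells as in Lemma \ref{cells}. Write $X_j,Y_j$ for
the ends of $Z_j$, and $f_j:W_j.Z_j\to U$ for the restriction of $f$. We define
finitely many maps to $U$, called \emph{charts}.
\begin{itemize}
\item Each point of $S$ gives a chart $1\to U$.
\item If $f_j$ is degenerate, the image $K_j$ of $W_j\to U$ is a chart.
\item If $f_j$ is nondegenerate, write its standard form as $m_j(h_j,e_jz)$.
Here $h_j:W_j\to U_j$, and $e_j$ is a nonempty tuple of maps $\chi w$. Let $Q_j$
be the image of $W_j\to U_j\times\hat Y_j$. It lies in $U_j\times Y_j$ by
closedness. We take two charts: the map $P_j=Q_j.Z_j\to U$ given by
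$(u,a)\mapsto m_j(u,e_ja)$, where $P_j$ is regarded as a closed subobject of
$U_j\times Z_j$, and the image $K_j$ of $W_j\times_{Y_j}X_j\to U$.
\end{itemize}
These images exist by induction. All charts other than the $P_j$ are closed
embeddings. We need three facts.

\smallskip
(i) \emph{Every plot of a chart lifts locally, and every point of a chart lifts
after a cover. A map to $P_j$ whose component in $Z_j$ lies in $X_j$ is sent
into $K_j$.}

For $P_j$, lift the component in $Q_j$ to $W_j$ by induction. Together with the
closedness of $K_j$, this also gives the second sentence. For $K_j$, lift to the
object of which it is the image. If $f_j$ is degenerate, then append the
variable $Z_j$.

\smallskip
(ii) \emph{A nondegenerate plot $x$ of $U$ that lifts locally lies in some
$K_j$, or has a lift to some $P_j$ whose component in $Z_j$ is a word.}

Let $q:W'\to W$ be the cover and $y:W'.Z.Z'_1\cdots Z'_r\to S$ the lift, with
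$r$ minimal. Regard $y$ as a plot in its last variable. It is nondegenerate, by
minimality if $r>0$ and by Remark \ref{persist} if $r=0$. So it is generic in a
cell $j$. If $f_j$ is degenerate, then $fy$ lies in $K_j$, and so does $x$ by
closedness.

Suppose that $f_j$ is nondegenerate. Then $fy$ is nondegenerate, which forces
$r=0$. Write the lift of $y$ to the cell as $(y_0,wz)$, so that
$x\circ(q.Z)=m_j(h_jy_0,e_jwz)$. Since $m_j$ is closed, $x=m_j(u,b)$ for some
$u$ and $b$. Lemma \ref{covers}(2) gives $b=e_jwz$. The map $(u,pwz)$ lies in
$Q_j$ after the cover $q.Z$, and hence lies in $Q_j$. So $(u,wz)$ is the
required lift.

\smallskip
(iii) \emph{Let $x$ be a plot of $U$ that is not in $K_j$. If $x$ has a lift to
$P_j$ whose component in $Z_j$ is a word, this is its only lift. If $x$ is
degenerate, so are all its lifts to $P_j$.}

For a lift $(u,a)$, the plot $x$ determines $u$ and $e_ja$. By (i), $a$ is
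degenerate or a word. If $a$ is degenerate, so is $e_ja$. If $a$ is a word, then
$e_ja$ and $x$ are nondegenerate, and any component $\chi wa$ of $e_ja$
determines $a$. Both assertions follow.

\smallskip
Let $I$ be the colimit of the join of the charts, and $\tilde I$ the objectwise
colimit. The terms of the join are equalisers in products of charts, so
$I\in\cT$. The fibre of $\tilde I(T)\to U(T)$ over $x$ is the join of the sets
of lifts of $x$ to the charts. We examine these fibres.

A point of $P_j$ is sent into $K_j$, by (i) and Theorem \ref{normal}(1). So over
a point the fibre is empty or contractible, and $I(1)\to U(1)$ is a
monomorphism. Over a nondegenerate plot, the three facts show that the fibre is
contractible if the plot lifts locally, and empty otherwise. Over a degenerate
plot, the fibres at $W$ and at $W.Z$ are equivalent. Indeed, both are
contractible if the plot lies in some $K_j$, and otherwise the sets of lifts
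agree by (iii). Theorem \ref{normal}(2) now gives
\[
I(W.Z)\simeq I(W)\sqcup
\{\text{nondegenerate plots } W.Z\to U\text{ that lift locally}\}.
\]
By induction on the source, $I\to U$ is a monomorphism. It is closed by Lemma
\ref{criterion}. Points of $I$ lift after a cover and nondegenerate plots lift
locally. As in Lemma \ref{covers}(1), it follows that every map to $I$ lifts
after a cover. So degenerate plots lift locally too.

Finally we show that $fy$ lies in $I$ for every $y:T\to S$, by induction on $T$.
This is clear for points and colimits, and for plots $y$ such that $y$ is
degenerate or $fy$ is nondegenerate. In the remaining case $y$ is generic in a
cell with $f_j$ degenerate, and $fy$ lies in $K_j\subset I$.
\end{proof}

\subsection{The reflection}

\begin{prop}\label{reflection}
The inclusion $\cM\subset\cT$ has a left adjoint. In particular $\cM$ has finite
colimits.
\end{prop}
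\begin{proof}
Let $S\in\cT$. The kernel pairs of the maps from $S$ to formal objects are
equalisers in $S\times S$, and they are closed under finite intersections. By
Theorem \ref{equalisers}(2), some $\varphi:S\to U$ has the smallest kernel pair.
Let $I\in\cM$ be its image. Choose a cover $q:T\to I$ and a map $y:T\to S$ with
$\varphi y=q$.

Let $\psi:S\to A$ be a map to a tame object, closed in a formal object $U'$. If
$qa=qb$, then $\psi ya=\psi yb$ by the choice of $\varphi$. So Lemma
\ref{covers}(3) gives $\bar\psi:I\to U'$ with $\bar\psi q=\psi y$, and
$\bar\psi$ lands in $A$ by closedness. By Lemma \ref{covers}(1) there is a cover
$r$ of $S$ with $\varphi r=qb=\varphi yb$ for some $b$. Hence
$\psi r=\psi yb=\bar\psi\varphi r$. Lemma \ref{covers}(2) shows that
$\psi=\bar\psi\varphi$ and that $\bar\psi$ is unique.
\end{proof}

\section{The model structure}\label{secmodel}

\subsection{A recognition principle}

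We use the following known facts about a model category $\cM$; see
\cite[7.5]{CIS} and \cite[Section 2]{BHH}. The $\infty$-category $L\cM$ has
finite limits and colimits. The functor $\cM\to L\cM$ preserves the initial
object and pushouts of spans of cofibrations between cofibrant objects. The
homotopy category of $L\cM$ is Quillen's homotopy category. In particular, every
arrow or span in $L\cM$ is equivalent to one formed by cofibrations between
cofibrant objects.

The next lemma is a form of the approximation theorem of Waldhausen and Cisinski
\cite[7.6]{CIS}.

\begin{lemma}\label{approx}
Let $G:\cD\to\cC$ be a conservative functor that preserves finite colimits,
between $\infty$-categories that have them. If each $\cD_{x/}\to\cC_{Gx/}$ is
essentially surjective, then $G$ is an equivalence.
\end{lemma}
\begin{proof}
Taking $x=0$ shows that $G$ is essentially surjective. Given $g:Gx\to Gy$, lift
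$(g,\id):G(x\sqcup y)\to Gy$ to a map $x\sqcup y\to y'$. Then $y\to y'$ is
invertible, and $x\to y'\simeq y$ lifts $g$. So $G$ is surjective on components
of mapping spaces. The hypotheses pass to coslices. Applying the conclusion
under $S^{n-1}\otimes x$ shows that $\Map(x,y)\to\Map(Gx,Gy)$ has the right
lifting property, in $\cS$, against $S^{n-1}\to *$ for all $n\ge0$. So it is an
equivalence.
\end{proof}

\begin{prop}\label{recognition}
Let $F:\cM\to\cC$ be a functor from a category to an $\infty$-category, both
with finite limits and colimits. Let $\mathcal I$ and $\mathcal J$ be classes of
maps of $\cM$ such that:
\begin{enumerate}
\item $F$ preserves $0$, $1$, pushouts along maps in $\mathcal I$, and pullbacks
along maps in $\mathcal J$;
\item for each map $f$ of $\cM$, every factorisation of $Ff$ is equivalent to
the image of a factorisation $f=pi$ with $i\in\mathcal I$ and $p\in\mathcal J$;
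\item a square from a map in $\mathcal I$ to a map in $\mathcal J$ has a
diagonal filler if its image in $\cC$ has one.
\end{enumerate}
Then $\cM$ is a proper model category. Its cofibrations and fibrations are the
retracts of maps in $\mathcal I$ and in $\mathcal J$ respectively, and its weak
equivalences are the maps inverted by $F$. Moreover $F$ induces an equivalence
$L\cM\simeq\cC$.
\end{prop}
\begin{proof}
The two-out-of-three and retract axioms are clear. Applying (2) to the two
trivial factorisations of $Ff$ gives the factorisation axiom. Conditions (1) and
(3) pass to retracts. A square in $\cC$ has a filler if its left or right side
is invertible, so (3) gives the lifting axiom. By (1), $F$ preserves pushouts
along cofibrations and pullbacks along fibrations, which gives properness.

By the facts recalled above, the induced functor $L\cM\to\cC$ is conservative
and preserves finite colimits. A map $FX\to c$ determines a factorisation of
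$F(X\to1)$, so it lifts by (2). Now apply Lemma \ref{approx}.
\end{proof}

\subsection{The signature of an $\infty$-category}

\begin{thm}\label{main}
A small $\infty$-category $\cC$ is the localisation of a model category if and
only if it has finite limits and colimits. The model category can then be chosen
small and proper, and pointed if $\cC$ is pointed.
\end{thm}
\begin{proof}
Necessity was recalled above. Suppose that $\cC$ has finite limits and colimits,
and declare all its maps to be projections. We build a signature together with
exact functors $F_\alpha:\cN_\alpha\to\cC$, in $\omega$ rounds. A round that
begins with $\cN_\alpha$ adjoins the following, in some well-order:
\begin{itemize}
\item a sort for each map $f$ of $\cN_\alpha$ and each factorisation of
$F_\alpha f$;
\item a letter for each square from some $i_Z$ to some $p_{Z'}$ in $\cN_\alpha$
and each diagonal filler of its image in $\cC$.
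\end{itemize}
The chosen factorisation or filler extends the functor at each step. Passing to
the colimit gives an exact functor $F:\cN\to\cC$. Every finite diagram in $\cN$
comes from the end of some round.

Let $\cM\subset\cN$ be the category of tame objects. It has finite limits by
Corollary \ref{limits} and finite colimits by Proposition \ref{reflection}. Let
$\mathcal I$ and $\mathcal J$ consist of the maps isomorphic to $i_Z$ and to
$p_Z$ respectively, for tame $Z$. We check the conditions of Proposition
\ref{recognition}.

By Corollary \ref{limits}, the limits and colimits in (1) are computed in $\cN$,
where $F$ preserves them. For (2), let $f:X\to Y$ be a map of tame objects. The
presentations of $X$ and $Y$ use finitely many tame sorts. These sorts, the map
$f$, a closed embedding $Y\to\hat Y$ and the expression of $\hat Y$ are all
present at the end of some round. The next round adjoins a sort for the given
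factorisation of $Ff$, and this sort is tame by Definition \ref{tame}. For (3),
the square is present at the end of some round, and the next round adjoins a
letter that fills it. So $\cM$ is a proper model category with $L\cM\simeq\cC$.

The three conditions pass to the functor of coslices $\cM_{1/}\to\cC_{1/}$. The
category $\cM_{1/}$ is pointed, and $\cC_{1/}\simeq\cC$ when $\cC$ is pointed.
This proves the last assertion.
\end{proof}

\end{document}
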